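\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Crig}{\mathcal C^{\mathrm{rig}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\si}{\mathsf i}
\newcommand{\sj}{\mathsf j}
\newcommand{\Tsl}{\mathbb T_{\mathfrak{sl}(\infty)}}
\newcommand{\op}{\mathrm{op}}
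\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ver}{Ver}

\title{Rigid hulls of tensor categories and Deligne's theorem without duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cC$ be a braided abelian category over an algebraically closed field, with exact tensor product, finite-dimensional morphism spaces and objects of finite length. Objects are not assumed to have duals. We prove that if $\cC$ has no zero divisors and has moderate growth, then it admits a universal exact faithful tensor functor to a rigid category $\Crig$ of moderate growth. To construct $\Crig$ we adjoin to every object a formal partner and a pairing, and then show that the growth condition forces each pairing to be a duality. As a consequence, the theorems of Deligne and of Coulembier--Etingof--Ostrik on fiber functors hold without rigidity. In characteristic zero, the symmetric categories in our class are exactly the representation categories of affine monoid superschemes. We also prove that a category with simple unit, in which every simple object pairs non-trivially with some object, is either rigid or has factorial growth.
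\end{abstract}

\tableofcontents

\section{Introduction}

In this paper a tensor category is a braided abelian monoidal category with exact tensor product and objects of finite length, and the existence of duals is not part of the definition. We ask when duals can be adjoined to such a category, when they are already present, and when the category consists of finite-dimensional representations.

Non-rigid tensor categories arise from universal problems. Dan-Cohen, Penkov and Serganova \cite{DPS} and Sam and Snowden \cite{SS} constructed the symmetric category $\Tsl$, which is universal for a pairing $X\otimes Y\to\one$. Chirvasitu and Penkov \cite{CP} solved the corresponding problem when $X$ and $Y$ come with subobjects, using representations of a Mackey Lie algebra. Longer filtrations were treated by Penkov and Tsanov \cite{PT}, and multilinear forms by Snowden \cite{Sn}. In each case one particular category is realized by representations. The universal pairing in $\Tsl$ is non-degenerate but is not a duality, and $\dim\End(X^{\otimes n})=n!$ for all $n$.

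For rigid symmetric categories there is a general theory. Deligne \cite{De2} proved that in characteristic zero those of moderate growth are representation categories of supergroups. Coulembier, Etingof and Ostrik \cite{CEO} proved an analogue in characteristic $p$. Duals are used throughout both proofs. Without duals one can still recover a monoid from a given fiber functor \cite{Sa}, but we know of no earlier criterion for a fiber functor to exist. The closest results that we know are two. Etingof and Penneys \cite{EP} deduce rigidity from a growth condition in \emph{semisimple} braided categories where candidate duals are given. O'Sullivan \cite{OS} constructs super Tannakian hulls of additive categories that are already rigid.

Our main result (Theorems \ref{th:main} and \ref{th:univ}) holds in every characteristic:
\begin{quote}
\emph{A tensor category $\cC$ of moderate growth without zero divisors has a universal exact faithful tensor functor to a rigid tensor category $\Crig$ of moderate growth. Every morphism of $\Crig$ comes from $\cC$ after tensoring with a suitable non-zero object of $\cC$.}
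\end{quote}
The model is the passage from polynomial to rational representations of $GL_n$, where one inverts the determinant. In general there is no determinant to invert, as $GL(1|1)$ already shows.

Instead we treat $\cC$ and its opposite category as a dual pair. As in \cite{CP}, the pairings first take values in a commutative algebra, and we pass to modules over that algebra to make them take values in the unit. We then discard torsion modules, as in \cite{NSS} and \cite{OS}. Applied to polynomial functors, this procedure gives $\Tsl$. When the growth is smaller than $n!$, there is a linear relation among $n!$ braids; this use of growth goes back to \cite{De2} and \cite{EP}. We use the relation as a substitute for Cramer's rule. It produces the coevaluations, and it also clears denominators in subobjects, which is what makes the new tensor product exact.

One consequence (Theorem \ref{th:rigid}) concerns categories with simple unit in which every simple object has a non-zero pairing. Such a category is rigid unless it has an object with $\dim\End(X^{\otimes n})\ge n!$ for all $n$. No semisimplicity is needed, and $\Tsl$ shows that the exception does occur.

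In Section \ref{se:app} we remove rigidity from the theorems of Deligne and of Coulembier, Etingof and Ostrik. We also show that the braid group representations attached to any Yang--Baxter operator come from a rigid category. Our method does not decide whether an arbitrary tensor category of factorial growth without zero divisors embeds in a rigid one, and it does not apply to tensor products that are only right exact.

\section{Preliminaries}\label{se:prel}

\subsection{Notation}

We work over an algebraically closed field $k$. Categories and functors are $k$-linear. The length of an object $X$ is $\ell(X)$, its identity morphism is $1_X$ or $1$, and the braiding is $c_{X,Y}\colon X\otimes Y\to Y\otimes X$. Associativity and unit constraints are suppressed. Our general reference is \cite{EGNO}.

\subsection{Tensor categories}

\begin{definition}
A \emph{tensor category} is an essentially small abelian braided monoidal category with objects of finite length, finite-dimensional morphism spaces, and a tensor product that is bilinear and exact in each variable. It is \emph{integral} if $\one\ne0$ and $X\otimes Y\neq0$ whenever $X,Y\ne0$. A \emph{tensor functor} is a braided monoidal functor.
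\end{definition}

In an integral category $D\otimes-$ is faithful for $D\ne0$. The unit is simple, because $U\otimes(\one/U)=0$ for every $U\subseteq\one$. A rigid tensor category with simple unit is integral, so integrality is necessary for the existence of a faithful tensor functor to such a category.

\begin{definition}
A tensor category has \emph{moderate growth} if for each object $X$ there is a constant $C$ with $\ell(X^{\otimes n})\le C^n$ for all $n\ge 1$. It is \emph{subfactorial} if for each object $X$ there is an $n\ge1$ with $\dim\End(X^{\otimes n})<n!$.
\end{definition}

Since $\dim\End(W)\le\ell(W)^2$, a category of moderate growth is subfactorial.

In a monoidal category we call $e\colon X\otimes Y\to\one$ an \emph{evaluation}, and $\eta\colon\one\to Y\otimes X$ its \emph{coevaluation}, if
\[
(e\otimes1_X)(1_X\otimes\eta)=1_X,\qquad (1_Y\otimes e)(\eta\otimes1_Y)=1_Y .
\]
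We use two standard facts. The Drinfeld center of a rigid monoidal category is a rigid braided category \cite[\S\S7.13, 8.5]{EGNO}. In a braided category, if $\eta\colon\one\to Y\otimes X$ is a coevaluation, then so is $c_{X,Y}^{-1}\eta$ \cite[\S7]{JS}. The next lemma is also well known.

\begin{lemma}\label{le:coker}
In an abelian monoidal category with exact tensor product, the cokernel of a morphism between objects with left duals has a left dual. The same holds for right duals.
\end{lemma}
\begin{proof}
Let $N$ be the cokernel of $u\colon G_1\to G_0$, and let $N'$ be the kernel of $u^*\colon G_0^*\to G_1^*$. The evaluation of $G_0$ induces $e\colon N'\otimes N\to\one$. By exactness, the bijections $\Hom(A,B\otimes G_r^*)\cong\Hom(A\otimes G_r,B)$ restrict to a bijection $\Hom(A,B\otimes N')\cong\Hom(A\otimes N,B)$, given by composition with $1_B\otimes e$. This holds for all $A$ and $B$, so $e$ is an evaluation. The other case is the mirror image.
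\end{proof}

\subsection{Comodules}\label{ss:comod}

Let $\cC$ be a tensor category. We write $\bar X$ and $\bar f\colon\bar Y\to\bar X$ for an object $X$ and a morphism $f\colon X\to Y$ regarded in $\cC^{\op}$. This is a tensor category with $\bar X\otimes\bar Y=\overline{X\otimes Y}$ and braiding $\overline{c_{X,Y}^{-1}}$. It is integral or subfactorial when $\cC$ is.

As an abelian category, $\cC$ is the category of finite-dimensional right comodules over a coalgebra $K$ \cite[Theorem 1.9.15]{EGNO}. Then $\bar X$ is the dual left comodule, and the Deligne product $\cC\boxtimes\cC^{\op}$ is the category of finite-dimensional $K$-bicomodules. It is a tensor category \cite[Propositions 1.11.2 and 4.6.1]{EGNO}, and each of its objects is a quotient of some $X\boxtimes\bar Y$. We write $\cB$ for its ind-completion, the category of all bicomodules, and $b$ for the braiding of $\cB$. The tensor product of $\cB$ is exact and preserves colimits.

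\subsection{A relation among braids}

\begin{lemma}\label{le:cramer}
Let $X\neq0$ be an object of an integral subfactorial tensor category. There are objects $P,H$, a non-zero endomorphism $a$ of $P$, and morphisms $\alpha\colon P\to X\otimes H$ and $\beta\colon X\otimes H\to P$ such that
\begin{equation}\label{eq:cramer}
1_X\otimes a=(1_X\otimes\beta)\,(c_{X,X}^{-1}\otimes1_H)\,(1_X\otimes\alpha).
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma_t$ act on $X^{\otimes n}$ by $c_{X,X}^{-1}$ in the positions $t,t+1$. Put $\gamma_r=\sigma_1\cdots\sigma_{r-1}$ for $1\le r\le n$, and consider the linear map
\[
\End(X^{\otimes(n-1)})^{\oplus n}\longrightarrow\End(X^{\otimes n}),\qquad (h_r)\longmapsto\sum_{r}(1_X\otimes h_r)\gamma_r .
\]
If it were injective for every $n$, we would have $\dim\End(X^{\otimes n})\ge n!$ for every $n$. So for some $n$ there is a non-zero $(h_r)$ in the kernel. Let $s$ be the least index with $h_s\ne0$. Then $s<n$, since $1_X\otimes h_s\ne0$. For $r>s$ the braid relations give
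\[
\gamma_r\gamma_s^{-1}=(\sigma_s^{-1}\cdots\sigma_2^{-1})\,\sigma_1\,(\sigma_2\cdots\sigma_{r-1}),
\]
and the two bracketed factors act as the identity on the first tensorand. Multiplying the relation on the right by $\gamma_s^{-1}$, we obtain
\[
1_X\otimes h_s=\sum_{r>s}(1_X\otimes\beta_r)\,\sigma_1\,(1_X\otimes\alpha_r)
\]
with $\alpha_r,\beta_r\in\End(X^{\otimes(n-1)})$. Take $P=X^{\otimes(n-1)}$, $a=h_s$ and $H=(X^{\otimes(n-2)})^{\oplus(n-s)}$, and let $\alpha$ and $\beta$ have components $\alpha_r$ and $\beta_r$.
\end{proof}

\section{The categories $\cG$ and $\Crig$}\label{se:main}

Most of this section is devoted to the following theorem.

\begin{theorem}\label{th:main}
Let $\cC$ be an integral subfactorial tensor category. There are a rigid tensor category $\Crig$ with simple unit and an exact faithful tensor functor $\si\colon\cC\to\Crig$ with the following properties.
\begin{enumerate}[(a)]
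\item Every object of $\Crig$ is a quotient of some $\si X\otimes(\si Y)^*$.
\item For every morphism $u$ of $\Crig$ there is $0\ne D\in\cC$ such that $1_{\si D}\otimes u$ is isomorphic to the image under $\si$ of a morphism of $\cC$.
\item If $\cC$ is symmetric, so is $\Crig$. If $\cC$ has moderate growth, so does $\Crig$.
\end{enumerate}
\end{theorem}

We call $\Crig$ the \emph{rigid hull} of $\cC$. From now on $\cC$ is integral. The growth hypothesis enters in \S\ref{ss:duals}.

\subsection{Definition of the object $\cO$}

Let $\cO\in\cB$ be the regular bicomodule $K$. Equivalently, $\cO$ is the coend of the objects $X\boxtimes\bar X$. It comes with morphisms $\iota_X\colon X\boxtimes\bar X\to\cO$, universal for the relations
\[
\iota_Y(f\boxtimes1)=\iota_X(1\boxtimes\bar f)\qquad(f\colon X\to Y).
\]
There is a unique multiplication on $\cO$ whose composition with $\iota_X\otimes\iota_Y$ is $\iota_{X\otimes Y}$. It is associative with unit $\iota_\one$. It is commutative with respect to $b$, since the relation for $f=c_{X,Y}$ gives $\iota_{Y\otimes X}\bigl(c_{X,Y}\boxtimes\overline{c_{X,Y}^{-1}}\bigr)=\iota_{X\otimes Y}$. For rigid $\cC$ this is the canonical algebra of \cite[\S7.9]{EGNO}.

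\subsection{Modules over $\cO$}

Let $\cM$ be the category of left $\cO$-modules in $\cB$. A left module $N$ is a bimodule, with right action equal to the left action composed with $b_{N,\cO}$. This makes $\cM$ a monoidal Grothendieck category under $\otimes_\cO$, which we write as $\otimes$; its unit is $\one=\cO$. The following facts about modules over a commutative algebra are standard \cite[\S8.8]{EGNO}.
\begin{itemize}
\item[$-$] The free module functor $E(Z)=\cO\otimes Z$ is exact and monoidal. The module $N\otimes E(Z)$ has underlying object $N\otimes Z$, so $-\otimes E(Z)$ is exact.
\item[$-$] The braiding $b_{Z,N}$ induces isomorphisms $\tau_{E(Z),N}\colon E(Z)\otimes N\to N\otimes E(Z)$, natural in $N\in\cM$. They lift $E$ to a braided functor from $\cB$ to the Drinfeld center of $\cM$. In particular $\tau_{E(Z),E(Z')}=E(b_{Z,Z'})$, and $E(Z)\otimes-$ is exact.
\end{itemize}
The modules $E(X\boxtimes\bar Y)$ generate $\cM$. We call their quotients \emph{finitely generated}. A finite sum of finitely generated submodules is finitely generated.

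Put $\si X=E(X\boxtimes\bar\one)$ and $\sj X=E(\one\boxtimes\bar X)$. Then
\[
\si X\otimes\sj Y=E(X\boxtimes\bar Y)=\sj Y\otimes\si X,
\]
and $\tau_{\si X,\sj Y}$ is this identification. The morphism $\iota_X$ induces a pairing $e_X\colon E(X\boxtimes\bar X)\to\one$, and
\begin{equation}\label{eq:e}
e_{X\otimes Y}=e_X\otimes e_Y,\qquad e_Y\,E(f\boxtimes1)=e_X\,E(1\boxtimes\bar f)\quad(f\colon X\to Y).
\end{equation}
The construction is unchanged if $\cC$ is replaced by $\cC^{\op}$, except that $\si$ and $\sj$ trade places. We refer to this as \emph{symmetry}.

\begin{lemma}\label{le:hom}
Let $A,B,X\in\cC$.
\begin{enumerate}[(a)]
\item The map $\phi\mapsto(e_B\otimes1_{\si X})\,E(\phi\boxtimes1)$ is a bijection
\[
\Hom_\cC(A,B\otimes X)\longrightarrow\Hom_\cM\bigl(E(A\boxtimes\bar B),\si X\bigr).
\]
\item For each $\beta\colon X\otimes A\to B$ there is $g\colon\si A\otimes\sj B\to\sj X$ with $e_X(1_{\si X}\otimes g)=e_B(\si\beta\otimes1_{\sj B})$.
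\item If $v\colon N\to\sj X$ is a morphism of $\cM$ with $e_X(1_{\si X}\otimes v)=0$, then $v=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For a bicomodule $N$ we have $\Hom_\cB(A\boxtimes\bar B,N)=\Hom(A,B\mathbin\square_KN)$. The cotensor product is a kernel, so it commutes with the exact functor $-\otimes X$ applied to the right comodule structure of $N$. Hence
\[
B\mathbin\square_K\bigl(\cO\otimes(X\boxtimes\bar\one)\bigr)=(B\mathbin\square_KK)\otimes X=B\otimes X .
\]
The identification $B\mathbin\square_KK=B$ is given by the coaction, that is, by $\iota_B$. This yields the stated bijection.

(b), (c) By (a) and symmetry, every $v\colon E(A\boxtimes\bar B)\to\sj X$ equals $(e_A\otimes1_{\sj X})E(1\boxtimes\bar\phi)$ for a unique $\phi\colon A\otimes X\to B$. By \eqref{eq:e} we have $e_X(v\otimes1_{\si X})=e_B\,E(\phi\boxtimes1)$. Composing with $\tau_{\si X,E(A\boxtimes\bar B)}=E(c_{X,A}\boxtimes1)$ and using naturality of $\tau$ gives
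\[
e_X(1_{\si X}\otimes v)=e_B\,E(\phi\,c_{X,A}\boxtimes1).
\]
For (b), take $\phi=\beta c_{X,A}^{-1}$. For (c) we may assume that $N=E(A\boxtimes\bar B)$. If the right side vanishes, then $\phi=0$ by the case $X=\one$ of (a).
\end{proof}

\subsection{The category $\cG$}

For $0\neq D\in\cC$ let $I_D\subseteq\cO$ be the image of $e_D$. By \eqref{eq:e} we have $I_DI_{D'}=I_{D\otimes D'}$, and $D\otimes D'\ne0$ because $\cC$ is integral. We say that $D$ \emph{kills} a module $N$ if $e_D\otimes1_N=0$. This is equivalent to $1_N\otimes e_D=0$, since the left and right actions differ by the braiding. A module is \emph{torsion} if each of its finitely generated submodules is killed by some $D\neq 0$.

Torsion modules are closed under subquotients and direct sums. They are closed under extensions because $I_DN$ is finitely generated when $N$ is. Let $\cG$ be the quotient of $\cM$ by this localizing subcategory. We use the same symbols for objects and morphisms of $\cM$ and for their images in $\cG$.

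\begin{proposition}\label{pr:G}
\begin{enumerate}[(a)]
\item The monoidal structure and the isomorphisms $\tau$ descend to $\cG$. The tensor product of $\cG$ is right exact, and tensoring with $E(Z)$ on either side is exact.
\item The module $\si X$ has no non-zero torsion submodule. The functor $\si\colon\cC\to\cG$ is exact and faithful.
\item Every non-zero morphism $N\to\one$ of $\cM$ becomes an epimorphism in $\cG$, and the unit of $\cG$ is simple. For $D\ne0$ the functor $\si D\otimes-$ on $\cG$ is exact and faithful.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) We must show that if $w\colon N\to N'$ has torsion kernel and cokernel, then so do $w\otimes1_Q$ and $1_Q\otimes w$ for every module $Q$. The tensor product of a torsion module with any module, in either order, is torsion. This settles the case of an epimorphism, and also the statement about cokernels.

Let $w$ be a monomorphism. Passing to a directed union, we may assume that some $D$ kills $N'/N$. Then $e_D\otimes1_{N'}=ws$ for a morphism $s\colon E(D\boxtimes\bar D)\otimes N'\to N$, and
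\begin{equation}\label{eq:s}
s(1\otimes w)=e_D\otimes1_N .
\end{equation}
Tensoring \eqref{eq:s} with $Q$ shows that $D$ kills $\ker(w\otimes1_Q)$. For $1_Q\otimes w$, use $1_{N'}\otimes e_D$ in the same way. The exactness statements pass to $\cG$ because every short exact sequence of $\cG$ is isomorphic to the image of one in $\cM$.

(b) Let $u\colon E(A\boxtimes\bar B)\to\si X$ be non-zero, corresponding to $\phi$ under Lemma \ref{le:hom}(a). By \eqref{eq:e}, $e_D\otimes u$ corresponds to $1_D\otimes\phi$, which is non-zero. So no $D$ kills the image of $u$. The exact functor $\si$ therefore sends non-zero objects to non-zero objects of $\cG$, and so it is faithful.

(c) A non-zero submodule of $\cO$ contains the image of $e_BE(\phi\boxtimes1)$ for some non-zero $\phi\colon A\to B$. By \eqref{eq:e} that image is $I_D$ with $D=\im\phi$, and $D$ kills $\cO/I_D$. Together with (b) this proves the first sentence. Hence $e_D\otimes1_N\colon\sj D\otimes\si D\otimes N\to N$ is an epimorphism in $\cG$, and $\si D\otimes N=0$ implies $N=0$.
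\end{proof}

\begin{remark}
If $\cC$ is the category of complex polynomial functors of finite length, then $\cO$ is the symmetric algebra on $V\boxtimes\bar V$, where $V$ is the identity functor. In this case $\cG$ is the generic category studied in \cite{NSS}, and is equivalent to the ind-completion of $\Tsl$. We will not use this.
\end{remark}

\subsection{Duals}\label{ss:duals}

For the rest of the section $\cC$ is subfactorial. Inside proofs we often write $X$ for $\si X$, and similarly for morphisms of $\cC$.

\begin{proposition}\label{pr:dual}
In $\cG$ the morphism $e_X$ is an evaluation, both as a morphism $\si X\otimes\sj X\to\one$ and as a morphism $\sj X\otimes\si X\to\one$.
\end{proposition}
\begin{proof}
By symmetry it suffices to prove the first assertion. Assume $X\ne0$, and write $Y=\sj X$, $e=e_X$ and $\tau=\tau_{X,Y}$. We begin in $\cM$. Naturality of $\tau_{X,-}$ with respect to $e$ gives
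\begin{equation}\label{eq:slide}
(e\otimes1_X)(1_X\otimes\tau)=(1_X\otimes e)(c_{X,X}^{-1}\otimes1_Y).
\end{equation}
Choose $P,H,a,\alpha,\beta$ as in Lemma \ref{le:cramer}. By Lemma \ref{le:hom}(b) there is $g\colon H\otimes\sj P\to Y$ with $e(1_X\otimes g)=e_P(\beta\otimes1)$. Put $Z=P\otimes\sj P$ and
\[
f=e_P(a\otimes1)\colon Z\to\one,\qquad
\zeta=\tau\,(1_X\otimes g)(\alpha\otimes1_{\sj P})\colon Z\to Y\otimes X .
\]
Using in turn \eqref{eq:slide}, the defining property of $g$, and \eqref{eq:cramer}, we find
\begin{align}
(e\otimes1_X)(1_X\otimes\zeta)
&=\bigl(1_X\otimes e(1_X\otimes g)\bigr)\bigl((c_{X,X}^{-1}\otimes1_H)(1_X\otimes\alpha)\otimes1_{\sj P}\bigr)\notag\\
&=(1_X\otimes e_P)\bigl((1_X\otimes\beta)(c_{X,X}^{-1}\otimes1_H)(1_X\otimes\alpha)\otimes1_{\sj P}\bigr)\notag\\
&=1_X\otimes f.\label{eq:snake1}
\end{align}
We also have
\begin{equation}\label{eq:snake2}
(1_Y\otimes e)(\zeta\otimes1_Y)=f\otimes1_Y .
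\end{equation}
Indeed, by \eqref{eq:snake1} the operation $v\mapsto e(1_X\otimes v)$ sends both sides to $e(1_X\otimes f\otimes1_Y)$, and this operation is injective by Lemma \ref{le:hom}(c).

Computing $(1_Y\otimes e\otimes1_X)(\zeta\otimes\zeta)$ once with \eqref{eq:snake1} and once with \eqref{eq:snake2} gives $\zeta\otimes f=f\otimes\zeta$.

Now pass to $\cG$. Since $a\ne0$, the morphism $f$ is non-zero in $\cM$ by Lemma \ref{le:hom}(a), and so it is an epimorphism in $\cG$. Let $N$ be its kernel. Restricting $\zeta\otimes f=f\otimes\zeta$ to $N\otimes Z$ shows that $\zeta|_N\circ(1_N\otimes f)=0$, so $\zeta|_N=0$. Therefore $\zeta=\eta f$ for some $\eta\colon\one\to Y\otimes X$. Cancelling the epimorphisms $1_X\otimes f$ and $f\otimes1_Y$ in \eqref{eq:snake1} and \eqref{eq:snake2} shows that $\eta$ is a coevaluation for $e$.
\end{proof}

It follows that the full subcategory $\cA\subseteq\cG$ on the objects $E(X\boxtimes\bar Y)$ is rigid monoidal. The next two lemmas clear denominators, first in $\sj X$ and then in morphisms.

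\begin{lemma}\label{le:clear}
For every $X\in\cC$ there are $H,P\in\cC$, a non-zero subobject $D\subseteq P$, and a morphism $\beta'\colon\si H\to\si P\otimes\sj X$ in $\cG$ whose image contains $\si D\otimes\sj X$.
\end{lemma}
\begin{proof}
Assume $X\ne0$ and keep the notation of the preceding proof. Put
\[
\beta^\flat=(1_Y\otimes\beta)(\eta\otimes1_H)\colon H\to Y\otimes P .
\]
Naturality of $\tau_{X,-}$ with respect to $\eta$ gives $(1_Y\otimes c_{X,X}^{-1})(\eta\otimes1_X)=(\tau\otimes1_X)(1_X\otimes\eta)$. Tensor \eqref{eq:cramer} on the left with $Y$ and precompose with $\eta\otimes1_P$. The result is $\eta\otimes a=(\tau\otimes1_P)(1_X\otimes\beta^\flat)\alpha$, that is,
\begin{equation}\label{eq:flat}
(\tau^{-1}\eta)\otimes a=(1_X\otimes\beta^\flat)\,\alpha .
\end{equation}
The object $X$, with $\tau_{X,-}$, lies in the Drinfeld center of $\cA$. Its dual there has underlying object $Y$ and coevaluation $\eta$, and the braiding of $X$ with this dual is $\tau$. Hence $\tau^{-1}\eta$ is the coevaluation of some $e'\colon Y\otimes X\to\one$. Tensor \eqref{eq:flat} on the left with $Y$ and apply $e'$. This gives
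\[
1_Y\otimes a=\beta^\flat\,(e'\otimes1_H)(1_Y\otimes\alpha).
\]
So the image of $\beta^\flat$ contains $Y\otimes D$, where $D=\im a$. Take $\beta'=\tau_{Y,P}\,\beta^\flat$.
\end{proof}

\begin{lemma}\label{le:mor}
For every morphism $u\colon\si X\to\si X'$ of $\cG$ there are $D\ne0$ and $\phi\colon D\otimes X\to D\otimes X'$ in $\cC$ with $1_{\si D}\otimes u=\si\phi$.
\end{lemma}
\begin{proof}
By Proposition \ref{pr:G}(b), $u$ is represented by a module map $N\to\si X'$, where $N\subseteq\si X$ and $\si X/N$ is torsion. Some $D$ kills this finitely generated quotient, so $e_D\otimes1_{\si X}$ lands in $N$. Thus $e_D\otimes u$ comes from a morphism $E((D\otimes X)\boxtimes\bar D)\to\si X'$ of $\cM$. By Lemma \ref{le:hom}(a) there is $\phi\colon D\otimes X\to D\otimes X'$ with
\[
(e_D\otimes1_{\si X'})(1_{\sj D}\otimes1_{\si D}\otimes u)=(e_D\otimes1_{\si X'})(1_{\sj D}\otimes\si\phi).
\]
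Since $e_D\colon\sj D\otimes\si D\to\one$ is an evaluation, $1_{\si D}\otimes u=\si\phi$.
\end{proof}

\subsection{Subobjects and length}

A subobject in $\cG$ is called finitely generated if it is the image of a morphism from some $E(A\boxtimes\bar Y)$. Every subobject is a directed union of finitely generated ones.

\begin{lemma}\label{le:sub}
Let $N_1,\dots,N_n$ be finitely generated subobjects of $\si X$ in $\cG$. There are $D\ne0$ and subobjects $S_r\subseteq D\otimes X$ in $\cC$ such that $\si D\otimes N_r=\si S_r$ inside $\si(D\otimes X)$ for all $r$.
\end{lemma}
\begin{proof}
If $D$ works for $N_r$, then so does $D'\otimes D$ for every $D'\ne0$. By means of $c_{D',D}\otimes1_X$, so does $D\otimes D'$. We may therefore treat a single subobject $N$, the image of $u\colon\sj Y\otimes A\to X$.

Apply Lemma \ref{le:clear} to $Y$, and put
\[
v=(1_P\otimes u)(\beta'\otimes1_A)\colon H\otimes A\longrightarrow P\otimes X .
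\]
Then $D\otimes N\subseteq\im v\subseteq P\otimes N$. Tensoring with $P/D$ is exact, so $(P\otimes N)\cap(D\otimes X)=D\otimes N$. Hence
\[
D\otimes N=\im v\cap(D\otimes X).
\]
By Lemma \ref{le:mor}, $1_{D'}\otimes v=\si\phi$ for some $D'\ne0$ and some morphism $\phi$ of $\cC$. Then $D'\otimes D\otimes N$ is the image under $\si$ of $\im\phi\cap(D'\otimes D\otimes X)$.
\end{proof}

Call $N\in\cG$ a \emph{fraction} if $\si D\otimes N\cong\si S$ for some $S\in\cC$ and some $D\ne0$. In that case there are natural isomorphisms
\[
\si D\otimes(N\otimes-)\cong\si S\otimes-,\qquad \si D\otimes(-\otimes N)\cong-\otimes\si S .
\]
By Proposition \ref{pr:G}, tensoring with a fraction on either side is exact, and it is faithful if the fraction is non-zero.

\begin{proposition}\label{pr:length}
If $\dim\End_\cC(X^{\otimes n})<n!$, then $\si X$ has length less than $n$ in $\cG$.
\end{proposition}
\begin{proof}
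It is enough to exclude a chain $0=N_0\subsetneq N_1\subsetneq\dots\subsetneq N_n\subseteq X$ of finitely generated subobjects. Indeed, finitely generated subobjects then satisfy the ascending chain condition, so every subobject is finitely generated.

Suppose such a chain exists, and choose $D$ and $S_r$ as in Lemma \ref{le:sub}. The objects $N_r$, $X/N_r$ and $N_r/N_{r-1}$ are fractions. We claim that
\begin{equation}\label{eq:swap}
c_{X,X}(N_r\otimes N_s)=N_s\otimes N_r .
\end{equation}
Naturality of $\tau_{X,-}$ gives $c_{X,X}(X\otimes N_s)=N_s\otimes X$. Next, the morphism
\[
c_{D\otimes X,X}=(c_{D,X}\otimes1)(1_D\otimes c_{X,X})
\]
carries $S_r\otimes X=D\otimes N_r\otimes X$ onto $X\otimes S_r=X\otimes D\otimes N_r$. The isomorphism $c_{D,X}\otimes1$ carries $D\otimes X\otimes N_r$ onto the same subobject. Cancelling $D$, we get $c_{X,X}(N_r\otimes X)=X\otimes N_r$. Intersecting the two equalities proves \eqref{eq:swap}.

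For a permutation $\pi$ of $\{1,\dots,n\}$ put $N_\pi=N_{\pi(1)}\otimes\dots\otimes N_{\pi(n)}$. By \eqref{eq:swap} there is a braid $T_\pi\in\End_\cC(X^{\otimes n})$ that carries $N_{\mathrm{id}}$ onto $N_\pi$. Consider the projection
\[
q_\pi\colon X^{\otimes n}\longrightarrow X/N_{\pi(1)-1}\otimes\dots\otimes X/N_{\pi(n)-1}.
\]
It maps $N_\pi$ onto the tensor product of the non-zero fractions $N_{\pi(t)}/N_{\pi(t)-1}$, which is non-zero. It annihilates $N_{\pi'}$ for $\pi'\ne\pi$, since $\pi'(t)<\pi(t)$ for some $t$. Thus $q_\pi T_{\pi'}$ is non-zero on $N_{\mathrm{id}}$ exactly when $\pi'=\pi$. The $n!$ endomorphisms $T_\pi$ are therefore linearly independent, a contradiction.
\end{proof}

In particular, if $\ell(X^{\otimes n})\le C^n$ for all $n$, then
\begin{equation}\label{eq:bound}
\ell(\si X)\le3C^2 ,
\end{equation}
because $m=\ell(\si X)$ is zero or satisfies $(m/3)^m\le m!\le C^{2m}$.

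\subsection{The category $\Crig$}

We define $\Crig$ to be the full subcategory of objects of finite length in $\cG$.

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Every object of $\Crig$ is a fraction.} By Lemma \ref{le:clear}, for $A,Y\in\cC$ there are $H$ and $D\neq0$ such that $\si D\otimes E(A\boxtimes\bar Y)$ is a subquotient of $\si(H\otimes A)$. The latter has finite length by Proposition \ref{pr:length}, and $\si D\otimes-$ is exact and faithful. So the generators $E(A\boxtimes\bar Y)$ have finite length, and $\Crig$ consists exactly of their quotients. In particular $\Crig$ is closed under tensor products.

If $N$ is a quotient of $E(A\boxtimes\bar Y)$, then $\si D\otimes N\cong N_2/N_1$ for subobjects $N_1\subseteq N_2$ of $\si(H\otimes A)$. Lemma \ref{le:sub} shows that $N_2/N_1$ is a fraction, and hence so is $N$.

\emph{Rigidity, (a) and (b).} The tensor product of $\Crig$ is exact, since all its objects are fractions. Every object is the cokernel of a morphism of $\cA$, so $\Crig$ is rigid by Proposition \ref{pr:dual} and Lemma \ref{le:coker}. Statement (a) holds because $\sj Y$ is dual to $\si Y$. For (b), first tensor $u$ with an object that puts its source and target in the image of $\si$, and then apply Lemma \ref{le:mor}.

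The unit is simple by Proposition \ref{pr:G}. By Lemma \ref{le:mor}, each element of the division algebra $\End(\one)$ is algebraic over $k$, so $\End(\one)=k$. Hence $\Hom(N,N')\cong\Hom(\one,N'\otimes N^*)$ is finite-dimensional.

\emph{The braiding.} Let $\cZ$ be the Drinfeld center of $\Crig$. It is abelian, rigid and braided, and the forgetful functor $\cZ\to\Crig$ is exact and faithful. The isomorphisms $\tau$ lift $\si$ to a braided functor $\cC\to\cZ$. Call the objects $\si X\otimes(\si Y)^*$ of $\cZ$ \emph{basic}. Up to isomorphism they are closed under tensor products and duals. Given two objects of $\cZ$, call a morphism between their underlying objects \emph{central} if it is a morphism of $\cZ$.

Every $u\colon\si X\to\si X'$ is central. Indeed, $1_{\si D}\otimes u$ is central for some $D\neq0$ by Lemma \ref{le:mor}, and $\si D\otimes-$ is faithful. Using the braiding and the dualities of $\cZ$ to move the duals from one side to the other, we see that every morphism between basic objects is central.

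Let $\cZ'\subseteq\cZ$ be the full monoidal subcategory of quotients of basic objects. Every object of $\Crig$ is the cokernel of a morphism between basic objects, so it lifts to $\cZ'$. Let $N\in\cZ'$, with a central epimorphism $G\to N$ from a basic object. Dualizing (a) gives a monomorphism $N\to G'$ of $\Crig$ into a basic object. It is central because the composite $G\to G'$ is. Now let $N_1\to N_2$ be a morphism of $\Crig$ between objects of $\cZ'$. The composite $G_1\to N_1\to N_2\to G_2'$ is central, and therefore so is $N_1\to N_2$. Thus $\cZ'\to\Crig$ is a monoidal equivalence. It transports to $\Crig$ a braiding for which $\si$ is braided.

\emph{Statement (c).} If $\cC$ is symmetric, the double braiding is trivial on the objects $\si X$. It is then trivial on their duals, on basic objects and on quotients of basic objects.

Suppose that $\cC$ has moderate growth. Let $\si D\otimes N\cong\si S$ with $D\ne0$, and let $\ell(S^{\otimes n})\le C^n$ for all $n$. Applying \eqref{eq:bound} to $S^{\otimes m}$ gives
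\[
\ell(N^{\otimes m})\le\ell\bigl((\si D)^{\otimes m}\otimes N^{\otimes m}\bigr)=\ell\bigl(\si(S^{\otimes m})\bigr)\le3C^{2m}. \qedhere
\]
\end{proof}

\subsection{Categories generated by dual pairs}

\begin{theorem}\label{th:rigid}
Let $\cC$ be a subfactorial tensor category with simple unit. Suppose that for each simple object $L$ there are an object $Y$ and a non-zero morphism $Y\otimes L\to\one$. Then $\cC$ is integral and $\si\colon\cC\to\Crig$ is an equivalence. In particular $\cC$ is rigid.
\end{theorem}
\begin{proof}
Every $D\ne0$ has a simple quotient, so there is an epimorphism $\epsilon\colon Y\otimes D\to\one$. Then $X$ is a quotient of $Y\otimes D\otimes X$ for every $X$, and $\cC$ is integral.

Let $u\colon\si X\to\si X'$, and write $1_{\si D}\otimes u=\si\phi$ as in Lemma \ref{le:mor}. Then
\[
u\circ\si(\epsilon\otimes1_X)=\si\psi,\qquad\text{where }\psi=(\epsilon\otimes1_{X'})(1_Y\otimes\phi).
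\]
Since $\si$ is faithful, $\psi$ vanishes on the kernel of the epimorphism $\epsilon\otimes1_X$. So $u$ comes from $\cC$, and $\si$ is full.

If $\si D\otimes N\cong\si S$, then $N$ is a quotient of $\si(Y\otimes S)$. Applying this again to the kernel, we present $N$ as the cokernel of a morphism between objects in the image of $\si$. As $\si$ is full and exact, $N$ lies in its essential image.
\end{proof}

\begin{remark}
For semisimple categories this is essentially the rigidity theorem of \cite{EP}. The growth hypothesis cannot be omitted. The category $\Tsl$ satisfies all the other hypotheses and is not rigid \cite{DPS,SS}, and its natural module $V$ has $\dim\End(V^{\otimes n})=n!$ exactly.
\end{remark}

\subsection{Universality}

\begin{theorem}\label{th:univ}
Let $\cC$ be an integral tensor category of moderate growth, and let $\cD$ be a rigid tensor category of moderate growth with simple unit. Every exact faithful tensor functor $F\colon\cC\to\cD$ is isomorphic to $F'\circ\si$ for an exact tensor functor $F'\colon\Crig\to\cD$. The functor $F'$ is unique up to monoidal isomorphism.
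\end{theorem}
\begin{proof}
We carry out the construction of this section for both categories and distinguish the results by subscripts. The functors $F$ and $F^{\op}$ induce a braided functor $\cB_\cC\to\cB_\cD$. The morphisms $\iota_{FX}$ define an algebra map from the image of $\cO_\cC$ to $\cO_\cD$. Extension of scalars, followed by the quotient functor, gives a colimit-preserving monoidal functor $\Phi\colon\cM_\cC\to\cG_\cD$. It sends $\si X$, $\sj X$ and $e_X$ to $\si FX$, $\sj FX$ and $e_{FX}$.

For $D\ne0$ the morphism $\Phi(e_D)$ is an epimorphism, because $FD\ne0$. Hence $\Phi$ annihilates torsion modules, and so it inverts epimorphisms with torsion kernel. Let $w$ be a monomorphism whose cokernel is killed by $D$. Then $\Phi(w)$ is an epimorphism. By \eqref{eq:s}, $\Phi(e_D)\otimes1$ vanishes on its kernel, so that kernel is zero. Passing to directed unions, we see that $\Phi$ inverts all monomorphisms with torsion cokernel.

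Thus $\Phi$ descends to a right exact monoidal functor $\cG_\cC\to\cG_\cD$. By Theorem \ref{th:main}(a) it maps $\Crig$ to $\cD^{\mathrm{rig}}$, which is $\cD$ by Theorem \ref{th:rigid}. The resulting functor $F'$ is exact, being right exact and compatible with duals. It preserves the braiding on the objects $\si X$, hence on basic objects and on their quotients.

For uniqueness, let $\theta$ be a monoidal isomorphism between the restrictions to $\cC$ of two extensions. It extends to the duals $(\si Y)^*$, and so to basic objects, compatibly with tensor products, evaluations and braidings. It is natural for each $u\colon\si X\to\si X'$, because it is natural for $1_{\si D}\otimes u$ and $FD\otimes-$ is faithful. It is therefore natural for all morphisms between basic objects. Every object of $\Crig$ is both a quotient and a subobject of basic objects, so $\theta$ extends uniquely to $\Crig$.
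\end{proof}

\section{Fiber functors and Yang--Baxter operators}\label{se:app}

\subsection{Characteristic zero}

Let $M$ be an affine monoid superscheme over $k$. Let $z\in M(k)$ satisfy $z^2=1$ and act on $M$ by conjugation as the parity automorphism. We write $\Rep(M,z)$ for the symmetric category of finite-dimensional super representations of $M$ on which $z$ acts as the parity operator.

We use Deligne's theorem in the following form. In characteristic zero, a rigid symmetric tensor category with simple unit, in which every object is annihilated by some Schur functor, has an exact faithful tensor functor to finite-dimensional super vector spaces over $k$. This is \cite[Th\'eor\`eme 0.6]{De2}; see \cite{Co} for the removal of the finite generation hypothesis.

\begin{theorem}\label{th:deligne}
Let $k$ have characteristic zero. For a symmetric tensor category $\cC$ the following are equivalent.
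\begin{enumerate}[(a)]
\item $\cC$ is integral and has moderate growth.
\item $\cC$ is integral and subfactorial.
\item $\cC$ has an exact faithful tensor functor to finite-dimensional super vector spaces.
\item $\cC$ is equivalent, as a symmetric tensor category, to some $\Rep(M,z)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications (d)$\Rightarrow$(a)$\Rightarrow$(b) are clear.

Assume (b). For each $X\in\cC$ the group algebra of some symmetric group $S_n$ acts non-faithfully on $X^{\otimes n}$, so a Schur functor annihilates $X$. This property is preserved by duals, tensor products and quotients \cite[\S1]{De2}. By Theorem \ref{th:main}(a) it holds for every object of $\Crig$. Composing $\si$ with the functor given by Deligne's theorem proves (c).

The implication (c)$\Rightarrow$(d) is the usual reconstruction, which does not need duals in $\cC$. Let $\omega$ be the functor in (c), and let $B$ be the coend of the super vector spaces $\omega(X)^*\otimes\omega(X)$. Then $\omega$ identifies $\cC$ with the finite-dimensional ungraded $B$-comodules \cite[Theorem 1.10.1]{EGNO}. The symmetric monoidal structure of $\omega$ makes $B$ a commutative superbialgebra; put $M=\operatorname{Spec}B$. The parity operators form a monoidal automorphism of $\omega$, that is, a point $z\in M(k)$. Each comodule has exactly one grading on which $z$ acts as parity, and with this grading it is a super representation of $M$. Hence $\cC\simeq\Rep(M,z)$.
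\end{proof}

\subsection{Positive characteristic}

Let $k$ have characteristic $p>0$. For an object $X$ of a symmetric tensor category, let $t$ be the identity minus the cyclic permutation of $X^{\otimes p}$, and put
\[
\Fr_r(X)=\frac{\ker t\cap\im t^{r-1}}{\ker t\cap\im t^{r}},\qquad1\le r\le p-1 .
\]
These functors commute with exact tensor functors. Let $\Ver_p$ be the Verlinde category, with simple objects $L_1,\dots,L_{p-1}$.

For a rigid symmetric tensor category $\cD$ with simple unit, $\Fr(X)=\bigoplus_r\Fr_r(X)\boxtimes L_r$ defines an additive monoidal functor $\cD\to\cD\boxtimes\Ver_p$ \cite{EO}. By \cite[Theorem 1.1]{CEO}, such a category $\cD$ has an exact faithful tensor functor to $\Ver_p$ if and only if it has moderate growth and $\Fr$ is exact.

\begin{theorem}\label{th:ceo}
A symmetric tensor category $\cC$ has an exact faithful tensor functor to $\Ver_p$ if and only if the following conditions hold.
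\begin{enumerate}[(a)]
\item $\cC$ is integral and has moderate growth.
\item The functors $\Fr_r$ preserve short exact sequences in $\cC$.
\item For every $X\ne0$, some $\Fr_r(X)$ is non-zero.
\end{enumerate}
\end{theorem}
\begin{proof}
The three conditions hold in $\Ver_p$ and are reflected by exact faithful tensor functors, so they are necessary.

Conversely, assume that they hold. By Theorem \ref{th:main}, $\Crig$ is symmetric and has moderate growth. Let $\Sigma$ be a short exact sequence in $\Crig$. Applying Theorem \ref{th:main}(b) to its monomorphism, we find $D\ne0$ and a short exact sequence $\Sigma'$ in $\cC$ with $\si D\otimes\Sigma\cong\si\Sigma'$. Then
\[
\Fr(\si D)\otimes\Fr(\Sigma)\cong\Fr(\si\Sigma')
\]
is exact by (b). By (c), $\Fr(\si D)$ is a non-zero object of the rigid category $\Crig\boxtimes\Ver_p$, so $\Fr(\Sigma)$ is exact. Now apply \cite[Theorem 1.1]{CEO} to $\Crig$ and compose with $\si$.
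\end{proof}

\begin{remark}
Suppose that $\cC$ is integral and finite, that is, has a projective generator. Tensoring with a fixed object multiplies lengths by at most a constant, so $\cC$ has moderate growth. If $Q$ is a projective generator of $\cC\boxtimes\cC^{\op}$, then every object of $\Crig$ is a quotient of a direct sum of copies of $E(Q)$. Hence $\Crig$ is finite \cite[2.14]{De1}. The preprint \cite{OA} asserts that every finite rigid symmetric tensor category in characteristic $p$ has an exact faithful tensor functor to a higher Verlinde category $\Ver_{p^n}$. Granting that result, the same holds for all finite integral symmetric tensor categories.
\end{remark}

\subsection{Yang--Baxter operators}

Let $V$ be a finite-dimensional vector space, and let $R$ be an invertible operator on $V\otimes V$ satisfying the braid equation. It defines an action of the braid group $B_n$ on $V^{\otimes n}$. The usual constructions of a rigid category from $R$ require a partial transpose of $R$ to be invertible. This fails, for example, for the identity operator when $\dim V\ge2$. The rigid hull needs no such condition.

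\begin{corollary}
For every $R$ as above there are a rigid tensor category of moderate growth with simple unit and an object $X$ in it such that, for all $n$, the actions of $k[B_n]$ on $V^{\otimes n}$ and on $X^{\otimes n}$ have the same kernel.
\end{corollary}
\begin{proof}
The Faddeev--Reshetikhin--Takhtajan bialgebra of $R$ is cobraided, and $V$ is a comodule with $c_{V,V}=R$ \cite[\S VIII.6]{Ka}. Its finite-dimensional comodules form an integral tensor category of moderate growth. Take $X=\si V$ in the rigid hull. The kernels agree because $\si$ is a faithful tensor functor.
\end{proof}

\end{document}
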